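\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
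\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\title{Lifting orders in number fields to the sphere spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which number fields contain an order that lifts to an $E_\infty$-ring over the sphere spectrum. A field $K$ has such an order if and only if, for each prime $\fp$ of $K$, some unramified prime of the same residue characteristic has residue degree dividing that of $\fp$. This excludes all Galois fields other than $\Q$, and it holds for a cubic field exactly when no prime is totally ramified. In particular, the sphere spectrum has finite free $E_\infty$-extensions of arbitrarily large rank whose $\pi_0$ is an integral domain. Locally, we show that the existence of a Frobenius lift is, up to finite index, the only obstruction to lifting a finite flat $\Z_p$-algebra. Both results come from a general existence theorem: an augmented commutative $\Z_p$-algebra lifts to the $p$-complete sphere as soon as its augmentation ideal $I$ is a free module and satisfies $I^2\subseteq 2p^4I$.
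\end{abstract}

\section{Introduction}

In this paper, we consider the problem of realizing number rings as commutative algebras over the sphere spectrum $S$. A \emph{lift} of a commutative ring $T$ is a connective $E_\infty$-ring $A$ with $A\wedge H\Z\simeq HT$. When $T$ is an order in a number field of degree $d$, this is an $E_\infty$-structure on a wedge of $d$ copies of $S$ which induces the multiplication of $T$ on $\pi_0$. Deciding which rings have lifts is a basic problem about structured ring spectra, since it asks how much of commutative algebra is already defined over $S$.

Away from the discriminant, an order is \'etale and lifts for formal reasons. By Minkowski's theorem, however, every number field other than $\Q$ is ramified somewhere. The question is therefore how much ramification a finite free $E_\infty$-algebra over the sphere can have.

\paragraph{Previous work.} Schw\"anzl, Vogt, and Waldhausen \cite{SVW} adjoined $n$th roots of unity to $E_\infty$-rings in which $n$ is invertible, and used topological Hochschild homology to show that $\Z[i]$ has no lift. \'Etale algebras lift in general \cite{HA}, and Rognes \cite{Rog} proved that $S$ has no nontrivial connected Galois extensions. The standard obstruction in the ramified case comes from the $K(1)$-local power operations of McClure and Hopkins \cite{BMMS,Hop}, which provide a lift of Frobenius on the $p$-completion of any liftable order. This rules out the ring of integers of every number field other than $\Q$. See Lawson \cite{Law} for this circle of ideas, and Devalapurkar \cite{Dev} for roots of unity at higher heights.

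The main positive results beyond the \'etale case concern monoid algebras and perfect rings, through the spherical Witt vectors of Lurie \cite{Ell} and Antieau \cite{Ant}. A finite flat $\Z_p$-algebra built from \'etale algebras and finite monoids has only abelian extensions of $\Q_p$ as residue fields in characteristic zero. For $n$ finite, Burklund \cite{Bur} found that $E_n$-structures are much more plentiful, and constructed them on the Moore spectra $S/p^k$ for $k$ large relative to $n$. That method stops short of $n=\infty$, as it must, since $S/p^k$ is never an $E_\infty$-ring. As far as we know, it was open whether any order in a number field other than $\Z$ has a lift.

\paragraph{Summary of results.} Our main result (Theorem \ref{thm-global}) classifies the number fields which contain a liftable order. We write $e(\fp)$ and $f(\fp)$ for the ramification index and residue degree of a prime $\fp$ over $\Q$.

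\paragraph{Theorem.} A number field $K$ contains an order which lifts to $S$ if and only if the following condition holds.
\begin{itemize}
\item[$(*)$] For every prime number $p$ and every prime $\fp$ of $K$ above $p$, there is a prime $\fq$ of $K$ above $p$ with $e(\fq)=1$ and $f(\fq)\mid f(\fp)$.
\end{itemize}

For example, an order of index $23^8$ in $\Z[x]/(x^3-x-1)$ has a lift. Condition $(*)$ is exactly what Frobenius lifts require, so the content of the theorem is that there are no further obstructions once we pass to a subring of finite index. Over the $p$-complete sphere $S_p$ this holds for all finite flat algebras, reduced or not (Theorem \ref{thm-local}).

\paragraph{Theorem.} Every finite flat commutative $\Z_p$-algebra $T$ with a lift of Frobenius has a subring containing $2p^4T$ which lifts to $S_p$.

\medskip

The source of these lifts is the following statement (Theorem \ref{thm-main}), in which the rank may be infinite and the constant does not depend on the algebra.

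\paragraph{Theorem.} Let $T=\Z_p\oplus I$ be an augmented commutative $\Z_p$-algebra. If $I$ is a free $\Z_p$-module and $I^2\subseteq 2p^4I$, then $T$ lifts to $S_p$.

\paragraph{Corollary.} Every finite extension of $\Q_p$ is a residue field of $\pi_0$ of a finite free $E_\infty$-algebra over $S_p$. Every number field is a residue field of $\pi_0$ of a finite free $E_\infty$-algebra over $S$.

\medskip

We classify fields rather than individual orders. In a field satisfying $(*)$, we do not determine exactly which orders lift, and we make no claim that the constant $2p^4$ is optimal.

\paragraph{Methods.} The hypothesis on $I$ makes its $n$-fold product divisible by a power of $p$ whose exponent is linear in $n$. Following Burklund \cite{Bur}, we treat this divisibility as Adams filtration, and use the Adams vanishing line to eliminate obstructions. This clears a range of stems which is also linear in $n$. It is enough for the $E_k$ operads with $k$ finite. It is not enough for the $E_\infty$ operad, whose obstruction groups involve homotopy fixed points for $\Sigma_n$, and hence all stems at once.

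To get around this, we use the operad $\cQ$ whose $n$th space is the $(n-1)$-skeleton of $E\Sigma_n$. After smashing with the finite free $\Sigma_n$-complex $\cQ(n)$, homotopy fixed points become homotopy orbits, and connectivity estimates apply again. There is no map of operads in spaces from the commutative operad to $\cQ$. We show that there is one on $p$-local chains, provided the product is multiplied by $2p^2$. Skeleta of $E\Sigma_n$ and the Lie representations also appear in Robinson's obstruction theory \cite{Rob}. There the skeleta filter the source operad, while here they are used to modify the target.

\paragraph{Structure of the paper.} Section 2 collects the facts we need about lifts, operads, and the Adams filtration. Section 3 introduces $\cQ$ and proves the existence theorem. Section 4 deduces the local and global classifications, and ends with examples.

\section{Preliminaries}

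We work in the $\infty$-category of spectra, and fix a prime $p$ until Section 4. The $p$-adic valuation is denoted by $\nu$. A spectrum is $c$-connective if its homotopy groups vanish in degrees below $c$.

\subsection{Lifts of commutative rings}

\begin{defn}
Let $B$ be a connective $E_\infty$-ring, and let $T$ be a commutative $\pi_0B$-algebra which is free as a module. A \emph{lift of $T$ to $B$} is an $E_\infty$-$B$-algebra $A$ which is a wedge of copies of $B$ as a $B$-module, together with an isomorphism of algebras $\pi_0A\cong T$.
\end{defn}

For $B=S$, this agrees with the notion in the introduction by the Hurewicz theorem. Finite products and tensor products of liftable algebras are liftable. Recall that a $B$-module $M$ is \emph{flat} if $\pi_0M$ is flat over $\pi_0B$ and $\pi_*B\otimes_{\pi_0B}\pi_0M\to\pi_*M$ is an isomorphism. We will use two standard results.

\begin{thm}[{\cite[Theorem 7.5.0.6]{HA}}]\label{thm-etale}
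Every \'etale $\pi_0B$-algebra is $\pi_0$ of a flat $E_\infty$-$B$-algebra.
\end{thm}

\begin{thm}[{\cite[Chapter IX]{BMMS}, \cite{Hop}}]\label{thm-frob}
If $A$ is a $K(1)$-local $E_\infty$-ring, then $\pi_0A$ has a lift of Frobenius, that is, a ring endomorphism $\varphi$ with $\varphi(x)\equiv x^p \pmod p$ for all $x$.
\end{thm}

\subsection{Operads}

All our operads have one color and no nullary operations. We write $\Com$ for the operad in spaces with $\Com(n)=*$ for $n\geq1$. Its algebras are non-unital $E_\infty$-algebras, and adjoining a unit turns them into augmented $E_\infty$-algebras \cite[Section 5.4.4]{HA}.

Operads can be formed in any symmetric monoidal $\infty$-category, and lax symmetric monoidal functors carry operads to operads \cite{CH}. In particular, two operads in spectra have an aritywise smash product. For an operad $\cP$ in spectra, a map $\Com\to\cP$ means a map $\Sigma^\infty_+\Com\to\cP$, or equivalently a map $\Com\to\Omega^\infty\cP$.

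An object $X$ of a stable presentably symmetric monoidal $\infty$-category has an endomorphism operad in spectra, with terms $\map(X^{\otimes n},X)$. A map from $\Com$ to this operad makes $X$ a non-unital $E_\infty$-algebra \cite{Hau}.

\subsubsection{The Boardman--Vogt resolution}

Operads in spaces are modeled by topological operads, with aritywise weak equivalences and fibrations \cite{BM,CH}. Let $E\Sigma$ be the simplicial Barratt--Eccles operad, whose $n$th term $E\Sigma_n$ has $j$-simplices $\Sigma_n^{j+1}$. Let $\cW$ be the Boardman--Vogt resolution \cite{BV} of its geometric realization. This is a cofibrant model for $\Com$, and $\cW(1)=*$.

A point of $\cW(n)$ is a rooted tree with $n$ labeled leaves, in which each vertex has some number $r\geq2$ of inputs and is decorated by a point of $|E\Sigma_r|$, and each internal edge has a length in $[0,1]$. Edges of length $0$ are collapsed by composing decorations. Let $\partial\cW(n)$ be the subspace where some edge has length $1$. We need the following properties.

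\begin{itemize}
\item[(W1)] The pair $(\cW(n),\partial\cW(n))$ is a free $\Sigma_n$-CW pair. An operad map $\cW\to P$ defined in arities below $n$ determines an equivariant map $\partial\cW(n)\to P(n)$. To extend the operad map to arity $n$ is to extend this map equivariantly over $\cW(n)$.
\item[(W2)] Non-equivariantly, $\Sigma^\infty\cW(n)/\partial\cW(n)$ is a finite spectrum with cells of dimension at most $n-2$.
\end{itemize}

For (W2), filter by the number $j\leq n-2$ of internal edges. The spaces of decorations are contractible, so the $j$th filtration quotient is equivalent to a finite wedge of $j$-spheres.

\subsubsection{The bar construction}

Let $E$ be the dg operad of normalized $\Z_{(p)}$-chains on $E\Sigma$. Write $\mathrm{B}E$ for its operadic bar construction and $\Omega\mathrm{B}E$ for the cobar construction on $\mathrm{B}E$. Let $\Lie(n)$ be the multilinear part of the free Lie algebra over $\Z_{(p)}$ on $n$ letters. The following facts hold over $\Z_{(p)}$; see \cite{Fre}, and \cite[Sections 6.4 and 6.5]{LV} for the formalism in (B3).

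\begin{itemize}
\item[(B1)] The counit $\Omega\mathrm{B}E\to E$ is a quasi-isomorphism.
\item[(B2)] For $n\geq2$, $\mathrm{B}E(n)$ is a non-negatively graded complex of finitely generated free $\Z_{(p)}[\Sigma_n]$-modules. Its homology is $L_n=\Lie(n)^\vee\otimes\mathrm{sgn}$, concentrated in degree $n-1$. Moreover, $\mathrm{B}E(2)=E(2)[1]$.
\item[(B3)] For a dg operad $P$, the complexes $\fg(n)=\Hom_{\Sigma_n}(\mathrm{B}E(n),P(n))$, $n\geq 2$, carry a graded pre-Lie product
$$\star:\fg(a)\otimes\fg(b)\to\fg(a+b-1),$$
for which the differential $\partial$ is a derivation. Operad maps $\Omega\mathrm{B}E\to P$ correspond to sequences of elements $\alpha_n\in\fg(n)$ of degree $-1$ such that
\begin{equation}\label{eq-MC}
\partial\alpha_n+\sum_{\substack{a+b=n+1\\ a,b\geq2}}\alpha_a\star\alpha_b=0.
\end{equation}
In arity $2$, the operad map is the chain map $E(2)\to P(2)$ corresponding to $\alpha_2$.
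\end{itemize}

\subsection{The Adams filtration on the sphere}

We encode the Adams filtration in a graded $E_\infty$-ring, using the construction of \cite{GIKR} with $H\F_p$ in place of $MU$; see also \cite{Pst}. Let $C^\bullet=H\F_p^{\wedge(\bullet+1)}$ be the Amitsur complex, a cosimplicial $E_\infty$-ring with totalization $S_p$. For $w\in\Z$, put
$$R_w=\Tot(\tau_{\geq w}C^\bullet).$$
The Whitehead tower is a lax symmetric monoidal functor, so $R=(R_w)$ is an $E_\infty$-algebra in $\Z$-graded spectra. We have $R_0=S_p$, and the maps $\tau_{\geq w}C^\bullet\to C^\bullet$ induce a map of $E_\infty$-$S_p$-algebras $\bigvee_wR_w\to S_p$.

\begin{lem}\label{lem-adams}
Let $m\geq0$. The spectrum $R_{2m}$ is connective, the map $\pi_0R_{2m}\to\Z_p$ is injective with image $p^{2m}\Z_p$, and $\pi_iR_{2m}=0$ for $0<i<m$.
\end{lem}

\begin{proof}
Write $\Ext^{s,t}$ for the cohomology of the mod $p$ Steenrod algebra. The Bousfield--Kan spectral sequence for $\pi_{t-s}R_{2m}$ has $E_2^{s,t}=\Ext^{s,t}$ for $t\geq2m$, and $E_2^{s,t}=0$ otherwise. All partial totalizations have finite homotopy groups, so it converges completely. It maps to the Adams spectral sequence of the sphere by the evident inclusion of $E_2$-terms.

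The groups $\Ext^{s,t}$ vanish for $t<s$, which gives connectivity. The group $\Ext^{s,s}\cong\F_p$ detects $p^s$. By naturality, these classes are not boundaries in the spectral sequence for $R_{2m}$. Thus $\pi_0R_{2m}\to p^{2m}\Z_p$ is a map of complete filtered groups which is an isomorphism on associated gradeds.

Finally, the vanishing theorem of Adams and Liulevicius \cite[Theorem 3.4.5]{Rav} implies that, at every prime, $\Ext^{s,t}=0$ for $0<t-s<2s-3$. Suppose that $0<i<m$, $t-s=i$, and $t\geq2m$. Then $2s-3\geq4m-2i-3>i$. Hence the $E_2$-term is zero in stem $i$.
\end{proof}

\section{Skeleta of the Barratt--Eccles operad and rescaled products}

In this section, we prove the existence theorem. We first map the commutative operad to the chains on an operad of finite free complexes. We then show that smashing with such complexes allows $E_\infty$-structures to be lifted along highly connected maps of operads.

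\begin{defn}
For $n\geq1$, let $\cQ(n)$ be the $(n-1)$-skeleton of the simplicial set $E\Sigma_n$.
\end{defn}

The product $\cQ(a)\times\cQ(b)$ has dimension at most $a+b-2$, so the partial compositions of $E\Sigma$ carry it into $\cQ(a+b-1)$. Therefore $\cQ$ is a suboperad of $E\Sigma$, and each $\cQ(n)$ is a finite free $\Sigma_n$-complex. Let $Q$ be the dg operad of normalized $\Z_{(p)}$-chains on $\cQ$. We have
\begin{equation}\label{eq-homology}
H_0Q(n)=\Z_{(p)},\qquad H_iQ(n)=0\quad\text{for }0<i<n-1.
\end{equation}

Let $\fg(n)$ be the complexes of (B3) for $P=Q$. Since $Q(n)$ is bounded, they consist of finitely generated free $\Z_{(p)}$-modules.

\begin{lem}\label{lem-exponent}
For $n\geq3$, the group $H_{-2}\,\fg(n)$ is annihilated by $n$.
\end{lem}

\begin{proof}
By (B2), $\fg(n)$ computes $\mathrm{RHom}_{\Sigma_n}(L_n[n-1],Q(n))$. The multilinear part of the free associative algebra on $n$ letters is the regular representation $\Z_{(p)}[\Sigma_n]$. It contains $\Lie(n)$, and left-normed bracketing defines an equivariant map back to $\Lie(n)$. The composite is multiplication by $n$, by the Dynkin--Specht--Wever theorem \cite[Theorem 1.4]{Reu}.

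The regular representation is unchanged by dualizing and by tensoring with the sign representation. Hence multiplication by $n$ on $L_n$ also factors through $\Z_{(p)}[\Sigma_n]$. It follows that multiplication by $n$ on $H_{-2}\,\fg(n)$ factors through
$$H_{-2}\,\mathrm{RHom}_{\Sigma_n}\big(\Z_{(p)}[\Sigma_n][n-1],Q(n)\big)=H_{n-3}Q(n).$$
For $n\geq4$, this group vanishes by \eqref{eq-homology}. For $n=3$ it is torsion-free, so it suffices to see that $H_{-2}\,\fg(3)$ is torsion. Its rationalization is $\Hom_{\Sigma_3}(L_3\otimes\Q,\Q)$, which is zero because $L_3\otimes\Q$ is the irreducible representation of dimension $2$.
\end{proof}

The exponents in Lemma \ref{lem-exponent} are unbounded. The next estimate shows that a single rescaling of the product nevertheless accounts for all of them. Put $\ell(n)=\lfloor\log_pn\rfloor$ and
$$v(n)=n-\nu(n!)+\ell(n).$$
Then $v(n)\geq1$ for all $n$, and $v(2)=2$ at every prime.

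\begin{lem}\label{lem-valuation}
If $a,b\geq2$ and $a+b=n+1$, then $v(a)+v(b)\geq v(n)+\nu(n)$.
\end{lem}

\begin{proof}
We may assume $a\leq b$. The difference of the two sides is
$$1+\nu\left(\frac{(n-1)!}{a!\,b!}\right)+\ell(a)+\ell(b)-\ell(n).$$
The fraction equals $\binom{n-1}{b}\big/\big(a(a-1)\big)$. At most one of $a$ and $a-1$ is divisible by $p$, so its valuation is at least $-\ell(a)$. Also $n<2b\leq pb$, so $\ell(n)\leq\ell(b)+1$. The difference is therefore non-negative.
\end{proof}

We regard $H\Z_{(p)}$ as the operad in spectra which is $H\Z_{(p)}$ in every arity $n\geq 1$.

\begin{prop}\label{prop-linear}
There is a map of operads $\beta:\Com\to\Sigma^\infty_+\cQ\wedge H\Z_{(p)}$ which sends the point of $\Com(2)$ to $2p^2\in H_0(\cQ(2);\Z_{(p)})=\Z_{(p)}$.
\end{prop}

\begin{proof}
We construct a solution of \eqref{eq-MC} with $\alpha_n\in p^{v(n)}\fg(n)$ for all $n$. The sum $N$ of the two vertices of $\cQ(2)$ is an invariant $0$-cycle. Let $\alpha_2$ correspond to the equivariant chain map
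$$E(2)\longrightarrow\Z_{(p)}\xrightarrow{\ p^2N\ }Q(2),$$
where the first arrow is the augmentation. Then $\partial\alpha_2=0$ and $\alpha_2\in p^{v(2)}\fg(2)$.

Let $n\geq3$, and suppose that $\alpha_2,\dots,\alpha_{n-1}$ have been chosen. Write $\alpha$ for their sum and $o_n$ for the component of $\alpha\star\alpha$ in arity $n$. By \eqref{eq-MC} in lower arities, $\partial o_n$ is the component in arity $n$ of
$$\alpha\star(\alpha\star\alpha)-(\alpha\star\alpha)\star\alpha.$$
Since $\alpha$ has odd degree, the pre-Lie identity says that twice this expression is zero. As $\fg(n)$ is torsion-free, $o_n$ is a cycle of degree $-2$.

By Lemma \ref{lem-valuation}, we can write $o_n=p^{v(n)}nz$ with $z\in\fg(n)$, and $z$ is again a cycle. By Lemma \ref{lem-exponent}, $nz=\partial h$ for some $h$. Setting $\alpha_n=-p^{v(n)}h$ completes the induction.

We now have a map of dg operads $\Omega\mathrm{B}E\to Q$, which is multiplication by $2p^2$ on $H_0$ in arity $2$. Apply the lax symmetric monoidal functor from chain complexes to $H\Z_{(p)}$-modules. The source becomes the operad $H\Z_{(p)}$ by (B1), and the target becomes $\Sigma^\infty_+\cQ\wedge H\Z_{(p)}$. Precomposing with the unit $\Com\to H\Z_{(p)}$ gives $\beta$.
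\end{proof}

\begin{prop}\label{prop-lifting}
Let $g:\cP\to\cP'$ be a map of operads in spectra. Suppose that the fiber $G_n$ of $\cP(n)\to\cP'(n)$ is $(n-2)$-connective for all $n\geq2$. Then every map of operads $\Com\to\Sigma^\infty_+\cQ\wedge\cP'$ lifts to $\Sigma^\infty_+\cQ\wedge\cP$.
\end{prop}

\begin{proof}
Represent $\Omega^\infty(\mathrm{id}\wedge g)$ by a fibration $P\to P'$ of topological operads, and the given map by an operad map $\cW\to P'$. We lift it by induction on the arity. In arity $1$, the lift is the unit of $P$. By (W1), the step in arity $n$ is an equivariant lifting problem for the free $\Sigma_n$-CW pair $(\cW(n),\partial\cW(n))$ against $P(n)\to P'(n)$.

Put $F_n=\Sigma^\infty_+\cQ(n)\wedge G_n$ and $Y_n=\Sigma^\infty\cW(n)/\partial\cW(n)$. As a space with $\Sigma_n$-action, $P(n)$ is the homotopy fiber of a map $P'(n)\to\Omega^\infty\Sigma F_n$. The lifting problem therefore has a single obstruction, which lies in
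$$\pi_{-1}\big(\map(Y_n,F_n)^{h\Sigma_n}\big).$$
By (W2), $Y_n$ is dualizable and its dual $DY_n$ is $(2-n)$-connective. Thus
$$\map(Y_n,F_n)\simeq\Sigma^\infty_+\cQ(n)\wedge DY_n\wedge G_n$$
is connective. The cells of $\cQ(n)$ give this spectrum a finite equivariant filtration whose quotients are induced from the trivial group. Its norm map is therefore an equivalence, so its homotopy fixed points agree with its homotopy orbits. The latter are connective, and the obstruction group is zero.
\end{proof}

We prove the existence theorem over an arbitrary flat base, since Section 4 requires the case of Witt vectors.

\begin{thm}\label{thm-main}
Let $B$ be a flat $E_\infty$-$S_p$-algebra, and put $\Lambda=\pi_0B$. Let $T=\Lambda\oplus I$ be an augmented commutative $\Lambda$-algebra such that $I$ is a free $\Lambda$-module and $I^2\subseteq2p^4I$. Then $T$ lifts to an augmented $E_\infty$-$B$-algebra.
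\end{thm}

\begin{proof}
The module $I$ is torsion-free, so $\mu(x,y)=xy/(2p^4)$ defines a commutative and associative $\Lambda$-bilinear product on $I$. Let $\mu_n:I^{\otimes n}\to I$ be its $n$-fold iterate, with $\mu_1$ the identity. Choose a basis $D$ of $I$.

Consider the graded $E_\infty$-ring $R^B=R\wedge_{S_p}B$. By flatness, $\pi_*R^B_w=\pi_*R_w\otimes_{\Z_p}\Lambda$. Forgetting the grading and extending scalars along $\bigvee_wR^B_w\to B$ gives a colimit-preserving symmetric monoidal functor $\Phi$ from graded $R^B$-modules to $B$-modules. Let $X$ be the free graded $R^B$-module with one generator of weight $2$ for each element of $D$. Then $\Phi X=\bigvee_DB$, and we identify $\pi_0\Phi X$ with $I$.

Let $\cE$ be the endomorphism operad of $X$. The module $X^{\otimes n}$ is free on generators of weight $2n$ indexed by $D^n$, so
$$\cE(n)\simeq\prod_{D^n}X_{2n}\simeq\prod_{D^n}\bigvee_DR^B_{2(n-1)}.$$
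By Lemma \ref{lem-adams}, $\cE(n)$ is connective and $\pi_i\cE(n)=0$ for $0<i<n-1$. The same lemma shows that $\Phi$ identifies $\pi_0\cE$ with the suboperad of the endomorphism operad of $I$ given by
$$\pi_0\cE(n)=p^{2(n-1)}\Hom_\Lambda(I^{\otimes n},I).$$
In particular, the operations $p^{2(n-1)}\mu_n$ define a map of operads $\gamma:H\Z_{(p)}\to H\pi_0\cE$.

Using Proposition \ref{prop-linear}, form the composite
$$\Com\xrightarrow{\ \beta\ }\Sigma^\infty_+\cQ\wedge H\Z_{(p)}\xrightarrow{\ \mathrm{id}\wedge\gamma\ }\Sigma^\infty_+\cQ\wedge H\pi_0\cE.$$
The truncation $\cE\to H\pi_0\cE$ is a map of operads, and its fiber in arity $n$ is $(n-1)$-connective. By Proposition \ref{prop-lifting}, the composite lifts to $\Sigma^\infty_+\cQ\wedge\cE$. Collapsing each $\cQ(n)$ to a point, we obtain a map $\Com\to\cE$. In arity $2$, it picks out $2p^2\cdot p^2\mu\in\pi_0\cE(2)$, which is the original product of $I$.

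Thus $X$ is a non-unital $E_\infty$-algebra. Consequently $\Phi X$ is a non-unital $E_\infty$-$B$-algebra, free as a module, with $\pi_0\Phi X\cong I$ as a ring. Adjoining a unit gives the required lift $B\vee\Phi X$.
\end{proof}

\section{Orders in $p$-adic algebras and number fields}

In this section, we compare Theorem \ref{thm-main} with the obstruction from Theorem \ref{thm-frob}, first at one prime and then over $\Z$. An \emph{order} in a finite-dimensional commutative algebra over $\Q$ or $\Q_p$ is a unital subring which is a full lattice over $\Z$ or $\Z_p$, respectively.

A finite flat commutative $\Z_p$-algebra is a finite product of complete local rings. A local factor with residue field $k$ is an algebra over the Witt vectors $W(k)$, in a unique way compatible with the residue fields. The next lemma is standard; compare \cite{BdS2}.

\begin{lem}\label{lem-augmentation}
Let $T$ be a finite flat commutative $\Z_p$-algebra with a lift of Frobenius. Then each local factor $T_0$ of $T$, with residue field $k$, admits a $W(k)$-algebra map $T_0\to W(k)$.
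\end{lem}

\begin{proof}
Let $\varphi$ be the lift of Frobenius. Since $T$ is torsion-free, the Dieudonn\'e--Dwork lemma gives a ring map $T\to W(T)$ with ghost components $(\mathrm{id},\varphi,\varphi^2,\dots)$. Composing with $W(T)\to W(k)$ gives a ring map $T\to W(k)$ which lifts the projection $T\to k$. As $W(k)$ is local, this map factors through $T_0$. The composite $W(k)\to T_0\to W(k)$ induces the identity on $k$, so it is the identity.
\end{proof}

\begin{thm}\label{thm-local}
Let $T$ be a finite flat commutative $\Z_p$-algebra.
\begin{enumerate}
\item If $T$ lifts to $S_p$, then $T$ has a lift of Frobenius.
\item If $T$ has a lift of Frobenius, then some $\Z_p$-subalgebra of $T$ containing $2p^4T$ lifts to $S_p$.
\end{enumerate}
In particular, a finite-dimensional commutative $\Q_p$-algebra has an order which lifts to $S_p$ if and only if it has an order with a lift of Frobenius.
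\end{thm}

\begin{proof}
The first statement is the known obstruction. If $A$ lifts $T$, then $KU_p\wedge_{S_p}A$ is an $E_\infty$-ring which is finite free over $KU_p$. It is therefore $K(1)$-local with $\pi_0$ equal to $T$, and Theorem \ref{thm-frob} applies.

For the second statement, use Lemma \ref{lem-augmentation} to write each local factor of $T$ as $W(k)\oplus J$, where $J$ is an ideal. The ideal $I=2p^4J$ is finitely generated and torsion-free over $W(k)$, hence free, and it satisfies $I^2\subseteq2p^4I$. By Theorem \ref{thm-etale}, $W(k)$ has a lift $B$ to $S_p$. By Theorem \ref{thm-main}, $W(k)\oplus I$ lifts to $B$, and hence to $S_p$. Now take the product over the local factors.
\end{proof}

\begin{lem}\label{lem-gluing}
Let $K$ be a finite product of number fields, and let $m$ be a positive integer divisible by all primes ramified in $K$. For each $p\mid m$, let $T_p$ be an order in $K_p=K\otimes\Q_p$ which lifts to $S_p$. Then
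$$T=\{x\in\cO_K[1/m]: x\in T_p\text{ for all }p\mid m\}$$
is an order in $K$ which lifts to $S$.
\end{lem}

\begin{proof}
Each $T_p$ has finite index in $\cO_K\otimes\Z_p$. Hence $T$ is an order, with $T[1/m]=\cO_K[1/m]$ and $T\otimes\Z_p=T_p$ for $p\mid m$.

Let $A_p$ be a lift of $T_p$. The higher homotopy groups of $S_p$ are torsion, so $A_p[1/p]$ is the discrete $E_\infty$-ring $HK_p$. By Theorem \ref{thm-etale}, there is a flat $E_\infty$-$S[1/m]$-algebra $A'$ with $\pi_0A'=\cO_K[1/m]$. It maps to each $HK_p$ through its $0$-truncation. Define $A$ to be the pullback of $E_\infty$-rings
$$A=A'\times_{\prod_{p\mid m}HK_p}\prod_{p\mid m}A_p.$$

The map $\cO_K[1/m]\oplus\prod T_p\to\prod K_p$ is surjective, because $\cO_K[1/m]$ is dense in the target and $\prod T_p$ is open. The Mayer--Vietoris sequence therefore shows that $A$ is connective and that $\pi_0A=T$. For $i>0$, it gives
$$\pi_iA=\pi_iA'\times\prod_{p\mid m}\pi_iA_p=T\otimes\Big(\pi_iS[1/m]\times\prod_{p\mid m}\pi_iS_p\Big)=T\otimes\pi_iS,$$
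where the last step uses that $\pi_iS$ is finite. These identifications are induced by multiplication. A basis of $T$ therefore defines an equivalence from a wedge of copies of $S$ to $A$.
\end{proof}

Condition $(*)$ makes sense for a finite product of number fields, whose primes are the primes of its factors. We prove the classification in this generality.

\begin{thm}\label{thm-global}
A finite product $K$ of number fields contains an order which lifts to $S$ if and only if it satisfies $(*)$.
\end{thm}

\begin{proof}
Suppose that an order $T\subseteq K$ lifts to $S$, and let $\fp$ be a prime above $p$. Then $T\otimes\Z_p$ lifts to $S_p$, so it has a lift of Frobenius by Theorem \ref{thm-local}. The map from $T\otimes\Z_p$ to the completed local ring $\cO_\fp$ factors through a local factor $T_0$. The residue field $k$ of $T_0$ embeds in that of $\fp$. By Lemma \ref{lem-augmentation}, there is a surjection $T_0\to W(k)$. After inverting $p$, it identifies $W(k)[1/p]$ with a factor $K_\fq$ of $K\otimes\Q_p$. The prime $\fq$ is unramified, and $f(\fq)=[k:\F_p]$ divides $f(\fp)$.

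Conversely, assume $(*)$, and let $p$ be ramified in $K$. For each ramified prime $\fp$ above $p$, choose an unramified prime $\fq(\fp)$ as in $(*)$. The condition on residue degrees allows us to choose an embedding $\cO_{\fq(\fp)}\to\cO_\fp$. For each unramified prime $\fq$ above $p$, put
$$M_\fq=\prod_{\fq(\fp)=\fq}\cO_\fp.$$
This is a finite free $\cO_\fq$-algebra, possibly zero, and $\cO_K\otimes\Z_p=\prod_\fq(\cO_\fq\times M_\fq)$. The subring
$$T_\fq=\{(x,y)\in\cO_\fq\times M_\fq: y-x\in2p^4M_\fq\}$$
has finite index. Projection to the first coordinate makes it an augmented $\cO_\fq$-algebra with augmentation ideal $2p^4M_\fq$. Since $\cO_\fq$ is \'etale over $\Z_p$, Theorems \ref{thm-etale} and \ref{thm-main} show that $T_\fq$ lifts to $S_p$. So does the order $T_p=\prod_\fq T_\fq$ in $K\otimes\Q_p$. Lemma \ref{lem-gluing}, with $m$ the product of the ramified primes, finishes the proof.
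\end{proof}

\subsection{Calculations}

We now apply Theorem \ref{thm-global} to specific fields.

\begin{cor}\label{cor-cubic}
No order in a Galois number field $K\neq\Q$ lifts to $S$. A cubic field contains an order which lifts to $S$ if and only if no prime is totally ramified in it.
\end{cor}

\begin{proof}
By Minkowski's theorem, some prime $p$ ramifies in $K$. If $K$ is Galois, then all primes above $p$ are ramified, so $(*)$ fails. In a cubic field, a ramified prime factors as $\fp^3$ or as $\fp^2\fq$ with $f(\fp)=f(\fq)=1$. The first case violates $(*)$, and the second satisfies it.
\end{proof}

\begin{ex}\label{ex-23}
Let $K=\Q(\theta)$, where $\theta^3=\theta+1$. Then $\cO_K=\Z[\theta]$ has discriminant $-23$, and $23\cO_K=\fp^2\fq$. The proof of Theorem \ref{thm-global} gives a lift of
$$T=\Z+\fp^8\fq^4=\Z+23^4\,\Z[\theta],$$
an order of index $23^8$. Indeed, $T\otimes\Z_{23}$ consists of the pairs $(x,y)\in\Z_{23}\times\cO_\fp$ with $y-x\in23^4\cO_\fp$. Thus $S\vee S\vee S$ has an $E_\infty$-structure for which $\pi_0$ is an integral domain.
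\end{ex}

\begin{cor}\label{cor-rank}
For every $j\geq1$, there is an $E_\infty$-ring which is a wedge of $3^j$ copies of $S$ and whose $\pi_0$ is an order in a number field.
\end{cor}

\begin{proof}
Let $a>2$ be an integer prime to $3$. The polynomial $x^3-ax-1$ has no rational root, so it defines a cubic field $K_a$, whose discriminant divides $4a^3-27$. If $p$ were totally ramified in $K_a$, the polynomial would be congruent to some $(x-r)^3$ modulo $p$. Comparing coefficients gives $r^3\equiv1$ and $3r\equiv0$, so $p=3$, and then $3\mid a$, a contradiction. By Corollary \ref{cor-cubic}, $K_a$ has a liftable order.

Choose such integers $a_1,\dots,a_j$ so that each $a_i$ is divisible by $4a_h^3-27$ for all $h<i$. This is possible because these numbers are prime to $3$, and it makes the numbers $4a_i^3-27$ pairwise coprime. By Minkowski's theorem, the Galois closures of the $K_{a_i}$ are then linearly disjoint, so $K_{a_1}\otimes\dots\otimes K_{a_j}$ is a field. The smash product of the $j$ lifts is the required $E_\infty$-ring.
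\end{proof}

\begin{cor}\label{cor-residue}
For every finite extension $L$ of $\Q_p$, some local order in $\Q_p\times L$ lifts to $S_p$. For every number field $K$, some order in $\Q\times K$ lifts to $S$.
\end{cor}

\begin{proof}
For the first claim, apply Theorem \ref{thm-main} with $I=2p^4\cO_L$. For the second, the factor $\Q$ supplies an unramified prime of residue degree $1$ above each $p$, so $\Q\times K$ satisfies $(*)$.
\end{proof}

Borger and de Smit \cite{BdS1} proved that a reduced $\Lambda$-ring which is finite flat over $\Z$ embeds in a product of cyclotomic fields. Corollary \ref{cor-residue} shows that no such restriction holds for finite free $E_\infty$-algebras over the sphere, either locally or globally.

\begin{rem}
Passing to a non-maximal order is necessary even for associative lifts. This follows from the argument of \cite{SVW} together with the calculation of Lindenstrauss and Madsen \cite{LM}. Suppose that $A\wedge H\Z\simeq H\cO_K$ as $E_1$-$H\Z$-algebras, for an $E_1$-ring $A$, and that $p$ ramifies in $K$. Then
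$$THH(\cO_K)\simeq THH(A)\wedge THH(\Z),$$
and $THH(A)\wedge H\Z$ computes the Hochschild homology of $\cO_K$ over $\Z$. The description of $H\Z$ as a Thom spectrum gives $THH(\Z)\simeq H\Z\wedge\Omega(S^3\langle3\rangle)_+$ \cite{BCS}, and this has $\Sigma^{2p-1}H\Z/p$ as a summand. Hence $THH_{2p}(\cO_K)$ contains the nonzero group $\Omega^1_{\cO_K/\Z}\otimes\F_p$. But $THH_*(\cO_K)$ vanishes in positive even degrees by \cite{LM}. So $K=\Q$.
\end{rem}

\end{document}
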